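\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\pv}{\partial_v^t}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title[Nonlinear inviscid damping without Sobolev scattering]{On the Euler equations near Couette flow: Nonlinear damping without Sobolev scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth solutions of the unforced, nonlinear Euler equations on $\T\times\R$ which start arbitrarily close to Couette flow in any given Sobolev norm and whose velocity converges strongly to a shear flow. Their vorticity profile converges in $L^2$, but its $H^s$ norm tends to infinity for every $s>0$, whichever shear is used to define the profile. This range of $s$ is optimal. The coexistence of inviscid damping and instability, known in this geometry for forced linear equations and linear models, therefore occurs in the nonlinear equations themselves. The damping of these solutions obeys no algebraic rate.
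\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A perturbation $u=(u_1,u_2)$ of Couette flow $(y,0)$ on $\T\times\R$, $\T=\R/2\pi\Z$, solves
\begin{align}\label{eq:euler}
\dt\omega+y\p_x\omega+u\cdot\nabla\omega=0,\qquad u=(-\p_y,\p_x)\Delta^{-1}\omega .
\end{align}
Without the nonlinearity, the profile $\omega(t,x+ty,y)$ is constant in time. As Orr observed \cite{Orr}, regularity of the profile then forces the velocity to converge to a shear flow. Convergence of the velocity is called \emph{inviscid damping}, and convergence of the profile is called \emph{scattering}. The known nonlinear damping theorems in this geometry deduce the former from control of the profile in very strong norms.

Zillinger \cite{Z} proposed that damping may survive when this control is lost. His main theorem concerns the \emph{linearized} equations with a time-periodic \emph{force}. For forces of stationary type it shows that the profile is bounded in $L^2$ and algebraically unstable in $H^s$ for all $s>0$, while the vorticity converges in $H^s$, $s<0$. The nonlinearity enters through one Duhamel iterate. The purpose of this article is to establish this behavior for \eqref{eq:euler} itself.

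The closest other results are the following.
\begin{itemize}
\item Small Gevrey perturbations damp and scatter, by Bedrossian and Masmoudi \cite{BM}. See \cite{IJ1,IJ2,MZ,HIZ} for channels and monotone shear flows. For vorticity small in $H^s$, $s<\frac32$, damping can fail \cite{LZ}. For smoother Sobolev data it is known on long, finite time intervals \cite{GL1}.
\item Deng and Masmoudi \cite{DM} proved norm inflation in $H^{9000}$ at a finite time, for data just below the Gevrey-2 class. They follow part of an echo chain, do not determine whether their solutions damp, and raise the problem of growth in infinite time.
\item Deng and Zillinger \cite{DZ} obtained damping together with divergence in Sobolev norms for a \emph{linear} equation around a low-frequency wave. They ask whether the nonlinear equations show such asymptotics.
\item For the Vlasov--Poisson equation, following Bedrossian's echo chains \cite{B}, Y.~Luo \cite{L} constructed a damped solution with small Gevrey-3 data whose profile converges in $H^{18}$ and diverges in $H^{1000}$.
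\item On $\R^2$, Guo and X.~Luo \cite{GL2} proved that damping can coexist with growth of H\"older norms modulo any shear. There the velocity decays because vorticity escapes in the $x$ direction, which is impossible on $\T\times\R$.
\end{itemize}

\subsection{Main results}
By a solution we mean $u\in C([0,\infty);H^\infty)$, where $H^\infty=\bigcap_mH^m$. We write $\bar g$ for the average of $g$ in $x$, and $g_{\neq}=g-\bar g$. The mean flow and the profile are
\[
U(t,y)=y+\bar u_1(t,y),\qquad W(t,x,y)=\omega(t,x+tU(t,y),y).
\]

\begin{thm}\label{thm:main}
There is $c_*>0$ with the following property. Let $u_0\in H^\infty(\R)$ satisfy $\|u_0\|_{H^3}\le c_*$, for instance $u_0=0$. For every $N\in\mathbb N$ and $\delta>0$ there is a solution of \eqref{eq:euler} with $\|u(0)-(u_0(y),0)\|_{H^N}\le\delta$ such that:
\begin{enumerate}
\item Inviscid damping holds. There is $u_\infty\in H^1(\R)$ with $u(t)\to(u_\infty(y),0)$ strongly in $L^2$, and $\omega(t)$ converges in $H^s$ for all $s<0$.
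\item The profile $W(t)$ converges in $L^2$.
\item For all $s>0$, $r<s$ and every real function $\Phi(t,y)$, the function $W_\Phi(t)=\omega(t,x+\Phi(t,y),y)$ satisfies
\[
\lim_{t\to\infty}\|W_\Phi(t)\|_{H^s}=\infty,\qquad
\limsup_{t\to\infty}t^{-r}\|W_\Phi(t)\|_{H^s}=\infty .
\]
Moreover, $u_\infty\notin H^{1+s}$ for all $s>0$.
\item For all $r>0$, $\limsup_{t\to\infty}t^r\|u_2(t)\|_{L^2}=\infty$.
\end{enumerate}
\end{thm}

The building block is a solution which runs through a complete echo chain and then damps. Let $\Pi_\eta$ project onto $y$-frequencies $\eta/2\le|\xi|\le2\eta$.

\begin{thm}[A complete echo chain]\label{thm:chain}
Let $0<\gamma\le\frac1{100}$ and $N\in\mathbb N$. For $\eta\ge\eta_*(\gamma,N)$ and every $L\ge1$ there is a solution of \eqref{eq:euler} with properties (1) and (2) above and
\begin{align}
\|u(0)\|_{H^N}+\sup_{t\ge0}\|u(t)\|_{H^1}&\le\sqrt L\,\eta^{-1+2\gamma},\label{eq:upper}\\
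\min\Big\{\|u_2(\eta)\|_{L^2},\ \inf_{t\ge2\eta}\|\Pi_\eta\bar\omega(t)\|_{L^2}\Big\}&\ge\sqrt L\,\eta^{-1-11\gamma}.\label{eq:lower}
\end{align}
\end{thm}

\begin{rem}
We comment on the scope of these statements.
\begin{itemize}
\item Since $\|\omega\|_{L^2}$ is conserved, the range $s>0$ cannot be enlarged. In particular, the growth for $-1<s\le0$ found in \cite{Z} for resonant forces has no unforced counterpart.
\item Gevrey data give $\|u_2(t)\|_{L^2}\lesssim t^{-2}$ \cite{BM}. By (4), no Sobolev smallness condition implies any algebraic rate, even among solutions that damp.
\item The parameter $L$ is the width in $y$ of the waves involved. Width $L=1$ already gives norm inflation in $H^s$ for $s>1+11\gamma$. Wide waves are used to reach all $s>0$.
\item The data in Theorem \ref{thm:main} consist of widely separated pieces. We claim neither compact support nor Gevrey regularity, and we do not treat the bounded channel of \cite{Z}. Whether \emph{all} small smooth perturbations damp is not decided here.
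\end{itemize}
\end{rem}

Several ideas are borrowed. Prescribing a low-frequency wave and a high-frequency packet at an intermediate time follows \cite{B,DM}. Accumulating infinitely many chains was proposed in \cite{DM} and carried out for Vlasov--Poisson in \cite{L}. Coordinates adapted to the mean flow, and weights which single out resonant frequencies, come from \cite{BM}. Placing norm inflation examples far apart is a device of Bourgain and Li \cite{BL}.

Two further ingredients allow us to control the solution for all times. First, the wave has amplitude barely larger than $\eta^{-1}$, so that everything except the chain is perturbative. Second, we prove a damping theorem from a large time $T$ which needs a radius of analyticity only slightly larger than $T^{-1}$, and so applies to the output of the chain.

\subsection{Organization of the Article}
\begin{itemize}
\item Section \ref{sec:chain} introduces notation and follows one chain up to time $\eta^{1+\gamma}$.
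\item Section \ref{sec:late} proves the damping theorem at large times.
\item Section \ref{sec:global} combines the two and proves Theorems \ref{thm:chain} and \ref{thm:main}.
\end{itemize}

\section{Model Case: A Single Echo Chain}\label{sec:chain}

We use the classical theory of smooth two-dimensional flows \cite[Chapter 3]{MB}, in which the Couette background only adds linear terms to the energy inequalities. Divergence-free $H^\infty$ data, given at any time, generate a unique global solution. The norms $\|\omega\|_{L^2}$ and $\|\omega\|_{L^\infty}$ are conserved. On bounded time intervals each $H^m$ norm, $m\ge3$, is bounded in terms of that of the data. The $L^2$ energy estimate for differences and interpolation then give continuous dependence in $H^\infty$.

Frequencies are denoted by $p=(k,\xi)\in\Z\times\R$, and $g(z,y)=\int\hat g(p)e^{i(kz+\xi y)}dp$, where $dp$ includes the sum over $k$. Given parameters $\eta\ge1$ and $0<\theta\le1$, set
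\[
|p|=|k|+|\xi|/\eta,\qquad\|G\|_*=\|G\|_{L^1}+\theta\|G\|_{L^2},\qquad\|g\|_\rho=\|e^{\rho|p|}\hat g\|_* .
\]
For $\rho\ge0$ the last norm is submultiplicative and controls $\|g\|_{L^\infty}+\theta\|g\|_{L^2}$. We adjoin constants to this algebra, with $\|1\|_\rho=1$. No implicit constant below depends on $\theta$.

For a weight $A(t,p)$ on a time interval, put $\|g\|_A=\|\sup_tA(t,p)|\hat g(t,p)|\|_*$. If
\[
\hat B(t,p)=\int_{t_0}^t\!\int n(s,p_1,p_2)\,\hat g_1(s,p_1)\hat g_2(s,p_2)\,dp_1\,ds,\qquad p=p_1+p_2,
\]
then Young's inequality gives
\begin{align}\label{eq:young}
\|B\|_A\le\Big(\sup_{t,p_1,p_2}\int_{t_0}^t\frac{A(t,p)\,|n(s,p_1,p_2)|}{A'(s,p_1)A''(s,p_2)}\,ds\Big)\|g_1\|_{A'}\|g_2\|_{A''}.
\end{align}
Let $D(t,p)=(k^2+(\xi-kt)^2)^{1/2}$ and $p_1\wedge p_2=k_1\xi_2-\xi_1k_2$. In bilinear estimates a weight with subscript $i$ is evaluated at $(s,p_i)$, and one without arguments at $(s,p)$. The product $p_1\wedge p_2=p\wedge p_2=p_1\wedge p$ is invariant under $\xi\mapsto\xi-ks$. Hence, for $i=1,2$,
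\begin{align}\label{eq:wedge}
|p_1\wedge p_2|\le\min\{\eta|p_1||p_2|,\ \eta|p||p_i|,\ DD_i\}.
\end{align}
We also use repeatedly that $\int_\R D^{-2}ds=\pi/k^2$ for $k\ne0$.

Now fix $\gamma$ and, without loss of generality, $N\ge3$. Set
\begin{gather*}
\beta=\gamma/20,\qquad K=\lceil N/\beta\rceil,\qquad\epsilon=\eta^{-1+\beta},\qquad\alpha=\eta^{-1-10\gamma},\\
T_0=\eta^{1/5},\qquad T_1=\eta^{1+\gamma},\qquad\theta=L^{-1/2}.
\end{gather*}
In this section $\eta$ is large, and constants may depend on $\gamma,N$ but not on $\eta,L$. Fix an even function $0\le\chi\in C_c^\infty(-1,1)$ with integral $1$ and let $\hat\varphi(\xi)=L\chi(L\xi)$, so that $\|\hat\varphi\|_*\approx1$. We write $f(t,z,y)=\omega(t,z+ty,y)$ and consider the solution with
\begin{align}\label{eq:data}
f(T_0)=P+S,\quad P=2\epsilon\varphi(y)\cos z,\quad S=2\alpha\eta^{-K\beta}\varphi(y)\cos(Kz+\eta y).
\end{align}

\begin{prop}\label{prop:chain}
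This solution satisfies:
\begin{enumerate}
\item $\|\omega\|_{L^2}\lesssim\sqrt L\epsilon$ and $\|u(0)\|_{H^N}+\sup_{0\le t\le T_1}\|u(t)\|_{H^1}\lesssim\sqrt L\epsilon^2T_1$.
\item $\|u_2(\eta)\|_{L^2}\gtrsim\sqrt L\alpha\eta^{-\beta}$, and $\|\Pi_\eta\bar\omega(t)\|_{L^2}\gtrsim\sqrt L\alpha$ for $2\eta\le t\le T_1$.
\item $\|f(T_1)\|_1\lesssim\epsilon$, and $\|\p_y^j\bar u_1(T_1)\|_1\lesssim\eta^{j-2-7\gamma}$ for $j=0,1,2$.
\end{enumerate}
\end{prop}

On $[T_0,T_1]$ equation \eqref{eq:euler} reads $f=P+S+\cB(f,f)$, where
\[
\widehat{\cB(g_1,g_2)}(t,p)=-\int_{T_0}^t\!\int\frac{p_1\wedge p_2}{D_1^2}\,\hat g_1(s,p_1)\hat g_2(s,p_2)\,dp_1\,ds .
\]
Let $\cR=\{(s,p):k\ne0,\ |\xi-ks|\le s/4\}$ be the resonant set. We split $\cB=\cB^r+\cB^n$ according to whether $(s,p_1)\in\cR$ or not.

To define the weight, let $\Lambda=\epsilon\eta\log^2\eta$ and $\langle p\rangle=1+|p|+\operatorname{dist}(\xi,\eta\Z)$. The latter is subadditive. Put $Z(p)=1$ if $k\ne0$, and $Z(0,\xi)=1+\eta/|\xi|$. Let
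\[
\sigma(s)=c\sum_{k\ne0,\ m\in\Z}(|k|+|m|)^{-3}(1+|m\eta-ks|)^{-2},
\]
with an absolute constant $c>0$ such that $\int_\R\sigma\le\frac12$. If $k\neq0$ and $m\eta$ is a point of $\eta\Z$ nearest to $\xi$, then $\langle p\rangle\ge|k|+|m|$ and $1+|m\eta-ks|\le2\langle p\rangle D$. Thus
\begin{align}\label{eq:sigma}
\langle p\rangle^{-5}D(s,p)^{-2}\lesssim\sigma(s)\qquad(k\ne0).
\end{align}
Finally, on $[T_0,T_1]$ set
\[
\lambda(t)=2-\int_{T_0}^t\Big(\sigma(s)+\frac1{4s\log\eta}\Big)ds\in[1,2],\qquad
A(t,p)=Z(p)\langle p\rangle^6\Lambda^{|k|}e^{\lambda(t)\langle p\rangle},
\]
and write $|g|_\cR=\|g\|_{A\mathbf 1_\cR}$. Note that $\|P\|_A\lesssim\epsilon\Lambda$, $|P|_\cR=0$ and $\|S\|_A\lesssim\alpha\log^{2K}\eta$.

\begin{lem}\label{lem:bil}
It holds that
\[
\|\cB^n(g_1,g_2)\|_A\lesssim\eta^{4/5}\log\eta\,\|g_1\|_A\|g_2\|_A,\qquad
\|\cB^r(g_1,g_2)\|_A\lesssim T_1|g_1|_\cR\|g_2\|_A .
\]
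\end{lem}

\begin{proof}
Let $\mathsf e=e^{-(\lambda(s)-\lambda(t))\langle p\rangle}$, so that
\begin{align}\label{eq:ck}
\int_{T_0}^t|\dot\lambda(s)|\langle p\rangle\,\mathsf e\,ds\le1 .
\end{align}
The integrand in \eqref{eq:young} is at most a constant times
\[
I=\frac{Z(p)\,|p_1\wedge p_2|\,\mathsf e}{Z(p_1)\,D_1^2\,\min_i\langle p_i\rangle^6}.
\]
If $k=0$, then $k_2=-k_1$ and $Z(p)|p_1\wedge p_2|=|k_1|(|\xi|+\eta)$. Together with \eqref{eq:wedge} this gives, for all $k$,
\[
Z(p)|p_1\wedge p_2|\le\eta\min\{|p_1||p_2|,\ \langle p\rangle|p_1|,\ \langle p\rangle|p_2|\}.
\]

Consider $\cB^n$. If $k_1=0$ we may assume $k\ne0$, and then $I\le|k|\mathsf e/\eta$. By \eqref{eq:ck}, $\int I\,ds\lesssim\eta^{-1}T_1\log\eta$. If $k_1\ne0$, then $D_1\ge s/4$ and $I\lesssim\eta\langle p\rangle\mathsf e/s^2$, so $\int I\,ds\lesssim\eta T_0^{-1}\log\eta$.

Consider $\cB^r$. If $\langle p_1\rangle\le\langle p_2\rangle$, then \eqref{eq:sigma} gives $I\lesssim\eta\sigma(s)\langle p\rangle\mathsf e$, so $\int I\,ds\lesssim\eta$. Otherwise $I\le\eta|p_1|D_1^{-2}$. On $\cR$ we have $\eta|p_1|\lesssim|k_1|T_1$, so $\int I\,ds\lesssim T_1$.
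\end{proof}

The echo chain is generated by $\cK g:=\cB^r(g,P)$. This operator is not small, but its powers are summable.

\begin{lem}\label{lem:K}
It holds that $\sum_{j\ge0}\|\cK^jg\|_A\le\eta^{2\gamma}\|g\|_A$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:bil}, $\|\cK g\|_A\lesssim\epsilon\Lambda T_1|g|_\cR$, and $\epsilon\Lambda T_1=\eta^{\gamma+2\beta}\log^2\eta$. It therefore suffices to show that $|\cK g|_\cR\le\frac12|g|_\cR$.

Let $(s,p_1),(t,p)\in\cR$ with $s\le t$, $k=k_1\pm1$ and $|\xi-\xi_1|\le1$. By symmetry assume $k_1\ge1$, and hence $k\ge1$. Since
\[
k-\tfrac14\le\xi/t\le(\xi_1+1)/s\le k_1+\tfrac14+T_0^{-1},
\]
we must have $k=k_1-1$. Then $\xi_1\ge kT_0$ and
\[
\log\frac ts\ge\log\Big(\frac{\xi}{\xi_1}\,\frac{k+3/4}{k+1/4}\Big)\ge\frac2{7k}-\frac2{kT_0}\ge\frac1{4k}.
\]
As $\langle p\rangle\ge\xi/\eta$ and $\langle p\rangle\le\langle p_1\rangle+3$, it follows that
\[
\frac{A(t,p)}{A(s,p_1)}\lesssim\frac1\Lambda\exp\Big(-\frac{\xi}{16k\eta\log\eta}\Big)\lesssim\frac{k\eta\log\eta}{\Lambda\xi}.
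\]
Moreover $|p_1\wedge p_2|\lesssim\xi$ and $\|\hat P\|_*\lesssim\epsilon$. Thus \eqref{eq:young}, with $A''=1$, yields
\[
|\cK g|_\cR\lesssim\epsilon\eta\Lambda^{-1}\log\eta\,|g|_\cR=|g|_\cR/\log\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
With $f=P+g$, and since $\cB^r(P,\cdot)=0$, the equation becomes
\[
g=(1-\cK)^{-1}\big[S+\cB^n(P+g,P+g)+\cB^r(g,g)\big].
\]
On the ball $\|g\|_A\le\eta^{-1-7\gamma}$, Lemma \ref{lem:bil} bounds the last two terms in the bracket by
\[
C\eta^{-6/5+4\beta}\log^5\eta+C\eta^{-1-13\gamma}\lesssim\alpha\eta^{-3\gamma},
\]
and their Lipschitz constant by $C\eta^{-1/5+2\beta}\log^3\eta+C\eta^{-6\gamma}\lesssim\eta^{-6\gamma}$. By Lemma \ref{lem:K} the right-hand side is a contraction of this ball. Owing to the factor $Z$, the fixed point has velocity in $H^\infty$, so it is our solution. We obtain
\begin{align}\label{eq:exp}
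\|g\|_A\le\eta^{-1-7\gamma},\qquad\Big\|g-\sum_{j\ge0}\cK^jS\Big\|_A\lesssim\alpha\eta^{-\gamma}.
\end{align}
Since $\p_y\bar u_1=-\bar g$, the first bound gives (3).

\underline{Ad (2):} By the proof of Lemma \ref{lem:K}, each application of $\cK$ in $\cK^jS$, except possibly the last, lowers $|k|$ by one. In particular $\cK^jS=0$ for $j>K$, and only $j=K-k$ contributes to the modes $k\in\{0,1\}$, $\xi>0$.

For $1\le l\le K$ and $|\xi_1-\eta|\le K$, the times at which $(l,\xi_1)$ is resonant lie in $[\frac{\eta}{l+1/2},\frac\eta{l-1/2}]$. The integral of $D_1^{-2}$ over these times is $(1+o(1))\pi/l^2$ as $\eta\to\infty$. For $k_2=-1$ we have $p_1\wedge p_2=\eta+O(1)$. Since $\hat\varphi\ge0$, downward induction on $k<K$ gives
\[
\widehat{\cK^{K-k}S}(t,k,\xi)=(1+o(1))\,\alpha\eta^{-K\beta}\prod_{l=k+1}^K\Big(-\frac{\pi\epsilon\eta}{l^2}\Big)\ \hat\varphi^{*(K-k+1)}(\xi-\eta),
\]
uniformly in $\xi>0$ and $\frac{\eta}{k+1/2}\le t\le T_1$. As $\epsilon\eta=\eta^\beta$, this function has $L^2_\xi$ norm comparable to $\sqrt L\alpha\eta^{-k\beta}$. The error in \eqref{eq:exp} has $L^2$ norm $O(\sqrt L\alpha\eta^{-\gamma})$. Taking $k=0$ gives the bound on $\bar\omega$. Taking $k=1$ and $t=\eta$, where $D\le K+1$ on the support, gives the bound on $u_2$.

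\underline{Ad (1):} Since $K\beta\ge N$, we have $\|f(T_0)\|_{W^{1,\infty}}\lesssim\epsilon$ and $\|f(T_0)\|_{H^N}\lesssim\sqrt L\epsilon$. The function $f$ is transported by the divergence-free field $X=(u_1-tu_2,u_2)(t,z+ty,y)$. On $\T\times\R$ one has $\|\nabla u\|_{L^\infty}\lesssim\|\omega\|_{W^{1,\infty}}$, because $\p_y\bar u_1=-\bar\omega$ and the kernel of $\Delta^{-1}$ on nonzero modes decays exponentially. Hence
\[
\|\nabla X\|_{L^\infty}\lesssim(1+t)^3\|f\|_{W^{1,\infty}},\qquad\|\nabla X\|_{H^{N-1}}\lesssim(1+t)^2\|f\|_{H^{N-1}}.
\]
By the usual transport and commutator estimates, the logarithmic derivatives of $\|f\|_{W^{1,\infty}}$ and $\|f\|_{H^N}$ are $O((1+t)^3\|f\|_{W^{1,\infty}})$. Since $\epsilon T_0^4\to0$, both norms at most double when we solve backwards to $t=0$.

It remains to bound $\|u\|_{L^2}$. We have $\|u_{\neq}\|_{L^2}\le\|\omega\|_{L^2}$ and $\bar u_1(T_0)=0$. Moreover $\dt\bar u_1=\overline{u_2\omega}$ has $L^2$ norm at most $\|\omega\|_{L^2}\|\omega\|_{L^\infty}\lesssim\sqrt L\epsilon^2$. Since $\epsilon T_1\ge1$, this proves (1).
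\end{proof}

\section{The Euler Equations at Large Times}\label{sec:late}

Over unbounded time intervals the change of the mean flow cannot be treated as an error, so we build it into the coordinates. In this section $\eta\ge1$, $\theta$ and $\beta$ are again free parameters.

\begin{defi}
A \emph{frame} is a function $V(y)$ with $V-\id\in H^\infty$ and $\inf V'>0$. We set $h_V=(V^{-1})'-1$. The \emph{state} of a solution at time $t$ in this frame is the pair $(f,a)$ given by
\[
\omega_{\neq}(t,x,y)=f(x-tV(y),V(y)),\qquad U(t,y)=V(y)+a(V(y)).
\]
For $V=U(t,\cdot)$ we write $F(t)$ and $h(t)$ for $f$ and $h_V$. We put $[h]_\rho=\|h\|_\rho+\|h'\|_\rho$, which is again submultiplicative.
\end{defi}

\begin{prop}\label{prop:late}
There is an absolute constant $c_0\in(0,\frac14)$ such that the following holds. Let $0<\beta\le\frac1{20}$, $0<\rho\le1$ and $T\ge T_*(\beta,\rho)$. Suppose that $U(T)$ is a frame and
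\begin{align}\label{eq:hyp}
\eta\le T^{1-13\beta},\qquad\|F(T)\|_\rho\le T^\beta/\eta,\qquad[h(T)]_\rho\le c_0 .
\end{align}
Then for all $t\ge T$, $U(t)$ is a frame and, with constants depending only on $\beta$,
\begin{align}
\eta\|F(t)-F(T)\|_{\rho/2}+[h(t)-h(T)]_{\rho/2}&\lesssim T^{-2\beta},\label{eq:late1}\\
t\|u_2(t)\|_{L^\infty}+\theta\|u_{\neq}(t)\|_{L^2}&\lesssim\eta^{-1}t^{-1+\beta},\label{eq:late2}\\
\theta\|U(t)-U(T)\|_{H^1}&\lesssim T^{-1}.\label{eq:late3}
\end{align}
\end{prop}

We keep the frame fixed on each interval $[T,2T]$ and update it by the next lemma.

\begin{lem}\label{lem:frame}
Let $(f,a)$ be the state at a time $t\ge\eta$ in a frame with $[h_V]_\rho\le1$. Let $0<d<\rho$ and suppose that $\nu:=t\|a\|_\rho/d+[a']_\rho\le\frac14$. Then $U(t)$ is a frame and
\[
\|F(t)-f\|_{\rho-d}\lesssim\nu\|f\|_\rho,\qquad[h(t)-h_V]_{\rho-d}\lesssim\nu .
\]
\end{lem}

\begin{proof}
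For real $r(v)$ with $t\|r\|_{\rho-d}\le2\nu d$, put
\[
G^r(z,v)=G(z-tr(v),v+r(v))=\sum_{j\ge0}\frac{r^j}{j!}(\p_v-t\p_z)^jG .
\]
Since $|\xi-kt|\le t|p|$ and $|p|^j/j!\le d^{-j}e^{d|p|}$, we have
\begin{align}\label{eq:comp}
\|G^r-G\|_{\rho-d}\le\sum_{j\ge1}(2\nu)^j\|G\|_\rho\le4\nu\|G\|_\rho .
\end{align}
So $r\mapsto-a^r$ preserves this ball and has Lipschitz constant at most $2\|a'\|_\rho\le\frac12$. Its fixed point satisfies $\id+r=(\id+a)^{-1}$. As $U(t)=(\id+a)\circ V$, we find
\[
F(t)=f^r,\qquad h(t)=g^r,\qquad h(t)'=\Big(\frac{g'}{1+a'}\Big)^r,\qquad g:=\frac{1+h_V}{1+a'}-1 .
\]
The claim follows from $[g-h_V]_\rho\lesssim\nu$ and \eqref{eq:comp}.
\end{proof}

\begin{lem}\label{lem:step}
Let $c_0$ be sufficiently small, let $T$ be large in terms of $\beta$, and let $\kappa=T^\beta$ and $7/\kappa\le\rho\le1$. Assume \eqref{eq:hyp} with $2c_0$ in place of $c_0$. Then for $T\le t\le2T$, $U(t)$ is a frame and \eqref{eq:late1}--\eqref{eq:late3} hold with absolute constants and with radius $\rho-6/\kappa$ in place of $\rho/2$.
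\end{lem}

\begin{proof}
\emph{The equations.} Let $V=U(T)$, $v=V(y)$, $z=x-tv$, $b=1/(1+h(T))$ and $\pv=\p_v-t\p_z$. Then $\p_y$ becomes $b\pv$, and $[b-1]_\rho\le4c_0$. Write the total velocity as $(V-b\pv\psi,\p_z\psi)$. Its vorticity is $-b+\varpi$, where
\begin{align}\label{eq:ell}
\varpi=\p_z^2\psi+b^2(\pv)^2\psi+bb'\pv\psi .
\end{align}
Put $\phi=\psi_{\neq}$, $f=\varpi_{\neq}$ and $q=-\p_v\bar\psi$, so that the state in the frame $V$ is $(f,a)$ with $a=bq$. Let $\{\psi,\varpi\}=\p_z\psi\,\p_v\varpi-\p_v\psi\,\p_z\varpi$. The nonzero modes of the vorticity equation and the mean momentum equation $\dt\bar u_1=-\p_y\overline{u_1u_2}$ become
\begin{align}\label{eq:sys}
\begin{split}
f(t)&=F(T)+bb'\int_T^t\p_z\phi\,ds-b\int_T^t\{\psi,\varpi\}_{\neq}\,ds,\\
q(t)&=\p_v\Big(b\int_T^t\overline{\p_v^s\phi\,\p_z\phi}\,ds\Big).
\end{split}
\end{align}

\emph{The weights.} Recall that $\kappa^{13}\eta\le T$. Set $w=\kappa\eta$, $H=T\kappa^{-3}$ and
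\[
M=1+\frac{H^2}{(D+w)^2},\qquad
E=\exp\Big(\Big(\rho-\frac{2+t/T}\kappa\Big)|p|+\min\Big\{\frac{|p|}\kappa,\kappa\Big\}\Big).
\]
Then $E$ is submultiplicative in $p$. We solve \eqref{eq:sys} on $[T,2T]$ in the norm
\[
X=\|f\|_{EM}+\|q\|_{EM(D+w)} .
\]
Shifting $\xi$ by $\xi'$ changes $D+w$ by a factor of at most $1+|\xi'|/w$, and $E$ by a factor of at most $e^{(\rho-2/\kappa)|\xi'|/\eta}$. Hence, for $g=g(v)$,
\begin{align}\label{eq:mult}
\|gG\|_{EM(D+w)^j}\lesssim\|g\|_{\rho-1/\kappa}\|G\|_{EM(D+w)^j},\qquad j=0,1,2 .
\end{align}
Next, for $T\le s\le t\le2T$,
\begin{align}\label{eq:time}
(EM)(t,p)\lesssim(EM)(s,p)\exp\Big(-\frac{|p|(t-s)}{2\kappa T}\Big).
\end{align}
Indeed, $E$ decays at twice this rate. If $k=0$, then $M$ is constant in time. If $|\xi|<|k|T/2$, then $1\le M\le2$. In the remaining case $|p|/(\kappa T)\ge|k|/(2w)$, while $M(t,p)/M(s,p)\le(1+|k|(t-s)/w)^2$.

\emph{The linear terms.} For $k\ne0$, either $M\le2$, or $|p|\ge\kappa^2$ and $M\le T^2\le e^{|p|/\kappa}$. Thus $\|F(T)\|_{EM}\lesssim\kappa/\eta$. With $\Delta_t=\p_z^2+(\pv)^2$, equation \eqref{eq:ell} gives
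\[
\Delta_t\phi=f-(b^2-1)(\pv)^2\phi-bb'\pv\phi .
\]
The symbols of $(\pv)^2\Delta_t^{-1}$ and $\pv\Delta_t^{-1}$ are bounded by $1$ for $k\ne0$. By \eqref{eq:mult} and a Neumann series, $f$ determines $\phi$ and $\|\Delta_t\phi\|_{EM}\le2\|f\|_{EM}$. Let $D^*=D$ for $k\ne0$ and $D^*=D+w$ for $k=0$. Then
\begin{align}\label{eq:psi}
\|\psi\|_{EMDD^*}\lesssim X .
\end{align}
Since $\int|k|D^{-2}ds\le\pi$, \eqref{eq:mult} and \eqref{eq:time} show that the linear integral term in \eqref{eq:sys} has norm $O(c_0X)$.

\emph{The quadratic terms.} We claim that these are given by a symmetric bilinear map of norm $O(\eta\kappa^{-2})$. By \eqref{eq:ell},
\begin{align*}
\{\psi,\varpi\}={}&\{\psi,\p_z^2\psi\}+b^2\{\psi,(\pv)^2\psi\}+bb'\{\psi,\pv\psi\}\\
&+2bb'\,\p_z\psi\,(\pv)^2\psi+(bb')'\,\p_z\psi\,\pv\psi .
\end{align*}
The coefficients do not depend on time, and $\|(bb')'\|_{\rho-1/\kappa}\lesssim w$. We remove them by \eqref{eq:mult} and symmetrize in $p_1,p_2$. With $\zeta_i=\xi_i-k_is$, the symbols of the three brackets are then constant multiples of $p_1\wedge p_2$ times $k_2^2-k_1^2$, $\zeta_2^2-\zeta_1^2$ and $\zeta_2-\zeta_1$. For $k\ne0$ each of these three factors is at most $D(D_1+D_2)$ in modulus. So all symbols in the equation for $f$ are $O(n)$, where
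\[
n=|p_1\wedge p_2|D(D_1+D_2)+|k_1|D_2(D_2+w)+|k_2|D_1(D_1+w)\qquad(k\ne0).
\]
For $q$ we estimate the time integral in \eqref{eq:sys} with the weight $EM(D+w)^2$, and accordingly set
\[
n=(D+w)^2|k_2|(D_1+D_2)\qquad(k=0).
\]
By \eqref{eq:young}, \eqref{eq:time} and \eqref{eq:psi}, the claim follows once we show
\begin{align}\label{eq:J}
J:=\frac{E}{E_1E_2}\,\frac{Mn}{M_1D_1D_1^*\,M_2D_2D_2^*}\lesssim\frac{\eta(1+|p|)}{\kappa^3T}+J',\qquad\int_T^{2T}J'ds\lesssim\frac\eta{\kappa^2},
\end{align}
with $J'\ge0$. By symmetry let $|p_2|\le|p_1|$. We use $D\le3T|p|$, and the same bound for $p_1$, and distinguish four cases:
\begin{itemize}
\item[I.] $|p_2|\ge\kappa^2$.
\item[II.] $|p_2|<\kappa^2$ and $k_2=0$.
\item[III.] $|p_2|<\kappa^2$, $k_2\ne0$ and $D_1\ge D_2/2$.
\item[IV.] $|p_2|<\kappa^2$, $k_2\ne0$ and $D_1<D_2/2$.
\end{itemize}
In the last three cases $|\xi_2|\le\kappa w$. In III and IV this gives $D_2\approx|k_2|T$.

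\underline{Ad I:} Here $E\le e^{-\kappa}E_1E_2$. Using \eqref{eq:wedge}, $D_i^*\ge1$ and $D\le D_1+D_2\le2D_1^*D_2^*$, we get
\[
\frac n{D_1D_1^*D_2D_2^*}\lesssim\frac{(D+w)^2}{D_1^*D_2^*}+w\lesssim D+w^2 .
\]
Thus $J\lesssim e^{-\kappa}T^4(1+|p|)$, which suffices.

\underline{Ad II:} We may assume $k=k_1\ne0$. Then $D_2=|\xi_2|$ and $|p_1\wedge p_2|=|k|D_2$, so $n\lesssim|k|D_2(D_1+\kappa w)^2$. Moreover $M/M_1\lesssim\kappa^2$ and $M_2D_2^*\gtrsim H^2/(\kappa w)$. Hence
\[
J\lesssim\frac{\kappa^3w|k|}{H^2}+\frac{\kappa^5w^3}{H^2}\frac{|k|}{D_1^2}.
\]
The first term is at most $\kappa^{10}\eta|p|/T^2\le\eta|p|/(\kappa^3T)$. The second has integral $O(\kappa^{14}\eta^3/T^2)=O(\eta\kappa^{-12})$.

\underline{Ad III:} Here $D\le3D_1$ and $D_1\gtrsim T$. If $k=0$, then
\[
J\lesssim\frac{(D^2+H^2)|k_2|}{D_1D_2^2}\lesssim\frac{\eta|p|}{T^2}+\frac1{\kappa^6T}.
\]
If $k\ne0$, then $|k_1|+|k_2|\le3\kappa^2|k|$ and
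\[
J\lesssim M\Big(\frac{|p_1\wedge p_2|D}{D_1D_2^2}+\frac{\kappa^2|k|}{T^2}\Big).
\]
For $D\ge H$ we use $M\le2$ and $|p_1\wedge p_2|\le\kappa^2\eta|p|$ to get $J\lesssim\kappa^2\eta|p|/T^2$. For $D<H$ we use $M\le2H^2/D^2$ and $|p_1\wedge p_2|\le DD_2$ to get $J\lesssim\kappa^2H^2/T^2=\kappa^{-4}$. This suffices, because $D<H$ forces $\eta|p|\ge T/2$. It is here that the factor $D$ gained by symmetrization is essential.

\underline{Ad IV:} Here $D\approx D_2$, so $M\lesssim1$. If $k\ne0$, then $n\lesssim D_2^2(|p_1\wedge p_2|+|k_1|+D_1/T)$. If $k=0$, then $n\lesssim D_2^2|k_2||\xi|=D_2^2|p_1\wedge p_2|$. In both cases $n\lesssim D_2^2\kappa^2\eta|p_1|$, and therefore
\[
J\lesssim\frac{\kappa^2\eta|p_1|(D_1+w)^2}{H^2D_1D_1^*}.
\]
Note that $|p_1|\le\kappa^2(1+|p|)$, and that $\eta|p_1|=D_1$ if $k_1=0$. So if $k_1=0$ or $D_1\ge w$, we obtain $J\lesssim\kappa^{10}\eta(1+|p|)/T^2$, which suffices. Otherwise $\eta|p_1|\lesssim|k_1|T$ and $J\lesssim\kappa^2Tw^2H^{-2}|k_1|D_1^{-2}$. This has integral $O(\kappa^{10}\eta^2/T)=O(\eta\kappa^{-3})$, and \eqref{eq:J} is proved.

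\emph{Conclusion.} The right-hand side of \eqref{eq:sys} has norm at most $C(\kappa/\eta+c_0X+\eta\kappa^{-2}X^2)$, with the corresponding bound for differences. For $c_0$ small and $T$ large it is a contraction on the ball $X\le2C\kappa/\eta$. The fixed point defines an $H^\infty$ solution, which is $u$ by uniqueness. By \eqref{eq:mult} and $\bar\varpi=-ba'$, we also have $\|a\|_{EM(D+w)}+\|\varpi\|_{EM}\lesssim\kappa/\eta$.

Let $\rho'=\rho-5/\kappa$, so that $E\ge e^{(\rho'+1/\kappa)|p|}$. Frequencies $|p|\ge\kappa^2$ then contribute $O(T^{-10})$ to each of the norms below. For $|p|<\kappa^2$ we have $D\approx|k|T$ if $k\ne0$, and $MD^*\gtrsim H^2/(\kappa w)$ if $k=0$. Hence, for $j=0,1,2$,
\begin{gather*}
T^2\|\p_z\phi\|_{\rho'}+T\|\pv\phi\|_{\rho'}\lesssim\kappa/\eta,\qquad
\eta\|\p_z\varpi\|_{\rho'}+\|\p_v\varpi\|_{\rho'}\lesssim\kappa^2,\\
\|\p_v\psi\|_{\rho'}+(\kappa w)^{-j}\|\p_v^ja\|_{\rho'}\lesssim\kappa^9T^{-2}.
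\end{gather*}
These bounds imply \eqref{eq:late2} and \eqref{eq:late3}. Inserted in \eqref{eq:sys}, they give
\[
\|f(t)-F(T)\|_{\rho'}\lesssim\kappa^{11}/(\eta T)\le\kappa^{-2}/\eta .
\]
Finally, Lemma \ref{lem:frame} applies at radius $\rho'$ with $d=1/\kappa$ and $\nu\lesssim\kappa^{10}/T+\kappa^{13}\eta^2/T^2\lesssim\kappa^{-3}$. This yields \eqref{eq:late1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:late}]
Apply Lemma \ref{lem:step} at the times $2^jT$, with $\kappa_j=(2^jT)^\beta$, $\rho_0=\rho$ and $\rho_{j+1}=\rho_j-6/\kappa_j$. If $T_*$ is large, then
\[
\rho_j\ge\rho/2\ge7/\kappa_j,\qquad\kappa_j+C\kappa_j^{-2}\le\kappa_{j+1},\qquad C\sum_j\kappa_j^{-2}\le c_0 .
\]
The hypotheses of the lemma therefore hold at every step, and the estimates follow by summing geometric series.
\end{proof}

\section{The Global Nonlinear Problem}\label{sec:global}

We first name the class of solutions in which the construction is iterated.

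\begin{defi}
Let $0<e\le c_0$. A solution is \emph{$e$-regular} if $U(t)$ is a frame for large $t$ and if, in the norms with $\eta=1$ and some $\rho,\theta\in(0,1]$,
\[
\limsup_{t\to\infty}\|F(t)\|_\rho<\infty,\qquad\limsup_{t\to\infty}\,[h(t)]_\rho<e .
\]
\end{defi}

Suppose that a solution satisfies \eqref{eq:hyp} with $\eta=1$ and $\beta=\frac1{20}$ at a time $T\ge T_*$. Since $W(t,x,y)=F(t,x,U(t,y))+1-\p_yU(t,y)$ and $\|\p_vF(T)\|_{L^\infty}\le T^\beta/\rho$, Proposition \ref{prop:late} gives
\begin{align}\label{eq:cauchy}
\sup_{t\ge T}\big(\|u(t)-u(T)\|_{L^2}+\|W(t)-W(T)\|_{L^2}\big)\le C(\rho,\theta)T^{-1/10}.
\end{align}
For an $e$-regular solution this applies at all large $T$. Together with \eqref{eq:late2}, it shows that such a solution has properties (1) and (2) of Theorem \ref{thm:main}. Using $\bar\omega=\frac h{1+h}\circ U$, we also have
\begin{align}\label{eq:reg}
\|u_{\neq}(t)\|_{L^2}=O(t^{-1/2}),\qquad\sup_{t\ge0}\|\bar\omega(t)\|_{H^1}<\infty .
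\end{align}

\subsection{Damping after one chain}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Take the solution \eqref{eq:data} and the parameters of Section \ref{sec:chain}. By Proposition \ref{prop:chain}(3), Lemma \ref{lem:frame} applies at time $T_1$ with $V=\id$, $\rho=1$, $d=\frac12$ and $\nu\lesssim\eta^{-7\gamma}$. Thus
\[
\|F(T_1)\|_{1/2}\le C\epsilon\le T_1^\beta/\eta,\qquad[h(T_1)]_{1/2}\lesssim\eta^{-7\gamma}.
\]
Since $(1+\gamma)(1-13\beta)>1$, Proposition \ref{prop:late} applies with $T=T_1$. The norm with parameter $\eta$ and radius $\frac14$ dominates the norm with parameter $1$ and radius $\frac1{4\eta}$. So by \eqref{eq:late1},
\begin{align}\label{eq:index}
\text{the solution is $\eta^{-\gamma/20}$-regular.}
\end{align}
From $\dt\bar u_1=\overline{u_2\omega}$ and \eqref{eq:late2} we get, for $t\ge T_1$,
\[
\|\bar u_1(t)-\bar u_1(T_1)\|_{L^2}\le\|\omega\|_{L^2}\int_{T_1}^\infty\|u_2\|_{L^\infty}ds\lesssim\sqrt L\,\epsilon\,\eta^{-2}.
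\]
Hence $\Pi_\eta\bar\omega$ changes by $O(\sqrt L\epsilon/\eta)=o(\sqrt L\alpha)$ after time $T_1$. Now \eqref{eq:upper} and \eqref{eq:lower} follow from Proposition \ref{prop:chain}(1),(2), because $\epsilon^2T_1=\eta^{-1+\gamma+2\beta}$ and $2\beta<\gamma$.
\end{proof}

\subsection{Infinitely many chains}
Equation \eqref{eq:euler} is invariant under the Galilean transformations $u^\ell(t,x,y)=u(t,x-\ell t,y-\ell)$. They act on $W$, $F$ and $h$ by translation in the last variable, and so preserve all our norms.

\begin{lem}\label{lem:glue}
Let $u^A$ be $e_A$-regular and $u^B$ be $e_B$-regular, with $e_A+e_B\le c_0$. For all $m\in\mathbb N$ and $\nu>0$ there are $\ell$ and an $(e_A+e_B)$-regular solution $u$ with
\begin{gather*}
\|(u-u^A-u^{B,\ell})(0)\|_{H^m}\le\nu,\\
\sup_{t\ge0}\big(\|u-u^A-u^{B,\ell}\|_{L^2}+\|W-W^A-W^{B,\ell}\|_{L^2}\big)\le\nu .
\end{gather*}
\end{lem}

\begin{proof}
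Take $\eta=1$, $\beta=\frac1{20}$, and $\rho,\theta$ small enough for both solutions. Fix $T\ge T_*$ so large that the right-hand side of \eqref{eq:cauchy} is at most $\nu/4$ and
\[
\|F^A(T)\|_\rho+\|F^B(T)\|_\rho\le T^\beta,\qquad
[h^A(T)]_\rho+[h^B(T)]_\rho+CT^{-2\beta}<e_A+e_B,
\]
where $C$ is the constant in \eqref{eq:late1}. Write $U^A(T)^{-1}=\id+R^A$, and likewise for $B$. Let $u$ be the solution determined at time $T$ by
\begin{align*}
U(T)^{-1}(v)&=v+R^A(v)+R^B(v-\ell),\\
F(T,z,v)&=F^A(T,z,v)+F^B(T,z,v-\ell).
\end{align*}
Then $h(T)=h^A(T)+h^B(T,\cdot-\ell)$. By the triangle inequality, \eqref{eq:hyp} holds for every $\ell$. Thus $u$ is $(e_A+e_B)$-regular and satisfies \eqref{eq:cauchy}.

Now let $\ell\to\infty$ with $T$ fixed. The functions $\omega_{\neq}(T)$ and $U(T)$ are obtained from the prescribed ones by inversion and composition, with changes of variables which move $y$ by a bounded amount. On $\{y\le\ell/2\}$ all terms coming from $B$ tend to zero in every Sobolev norm. On $\{y\ge\ell/2\}$ the same holds for $A$. Since $\|u\|_{H^j}\lesssim\|\omega_{\neq}\|_{H^j}+\|\bar u_1\|_{H^j}$, it follows that $(u-u^A-u^{B,\ell})(T)\to0$ in $H^\infty$.

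The sum $u^A+u^{B,\ell}$ solves the velocity equation up to the error $u^A\cdot\nabla u^{B,\ell}+u^{B,\ell}\cdot\nabla u^A$, which tends to zero in $L^1(0,T;L^2)$. All three solutions are bounded in each $C([0,T];H^j)$, uniformly in $\ell$. The $L^2$ energy estimate, run backwards from $T$, and interpolation show that $u-u^A-u^{B,\ell}\to0$ in each $C([0,T];H^j)$. Arguing on the two half cylinders again, $W-W^A-W^{B,\ell}\to0$ in $C([0,T];L^2)$.

For large $\ell$ this proves the claim on $[0,T]$, with $\nu/4$ in place of $\nu$. For $t\ge T$ we add \eqref{eq:cauchy} for each of the three solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $(\id+u_0)^{-1}=\id+R$. Then $R\in H^\infty$ and
\[
\int(1+|\xi|)|\widehat{R'}|\,d\xi\lesssim\|R\|_{H^3}\lesssim c_* .
\]
Truncating $\hat R$ to a large symmetric interval changes the shear by at most $\delta/2$ in $H^N$. If $c_*$ is small, the resulting stationary solution $u^0$ is $c_0/2$-regular, as one sees by taking $\rho$ and $\theta$ small.

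Let $\eta_0=1$. Given $u^{n-1}$ and $\eta_{n-1}$, set
\[
\gamma_n=\frac1{100n},\qquad\nu_n=2^{-n-2}\min\{\delta,c_0,\eta_{n-1}^{-1}\}.
\]
Using \eqref{eq:reg}, choose $\eta_n\ge\eta_*(\gamma_n,N+n)$ so large that $\eta_n^{-\gamma_n/20}\le\nu_n$ and
\begin{align}\label{eq:old}
\|u_2^{n-1}(\eta_n)\|_{L^2}+\sup_{t\ge0}\|\Pi_{\eta_n}\bar\omega^{n-1}(t)\|_{L^2}\le\eta_n^{-1/3}.
\end{align}
Apply Theorem \ref{thm:chain} with $\gamma_n$, $N+n$, $\eta_n$ and $\sqrt L=\eta_n^{1-3\gamma_n}$. The solution obtained is $\nu_n$-regular by \eqref{eq:index}. For it, the right-hand side of \eqref{eq:upper} is $\eta_n^{-\gamma_n}\le\nu_n$, and that of \eqref{eq:lower} is $\eta_n^{-14\gamma_n}$.

Combine this solution with $u^{n-1}$ by Lemma \ref{lem:glue}, with $m=N+n$ and $\nu=\eta_n^{-1}\le\nu_n$, and call the result $u^n$. This is possible at every step, because $c_0/2+\sum_n\nu_n<c_0$. We have
\begin{gather*}
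\|u^n(0)-u^{n-1}(0)\|_{H^{N+n}}\le2\nu_n,\\
\sup_{t\ge0}\big(\|u^n-u^{n-1}\|_{L^2}+\|W^n-W^{n-1}\|_{L^2}\big)\le3\nu_n .
\end{gather*}
So $u^n(0)$ converges in $H^\infty$ to data within distance $\delta$ of $(u_0,0)$ in $H^N$. Let $u$ be the corresponding solution. By continuous dependence, $u$ and its profile $W$ are the limits of $u^n$ and $W^n$. The convergence in $L^2$ is uniform in $t\ge0$. Hence $W(t)$ converges in $L^2$, and $u(t)$ converges in $L^2$ to a shear $(u_\infty,0)$. Since $\|\omega\|_{L^2}$ is conserved, $u_\infty\in H^1$ and $\omega(t)$ converges in $H^s$ for $s<0$. This proves (1) and (2).

We have $\sum_{j>n}3\nu_j\le\eta_n^{-1}$. By \eqref{eq:lower} and \eqref{eq:old}, for large $n$,
\begin{align*}
\min\Big\{\|u_2(\eta_n)\|_{L^2},\inf_{t\ge2\eta_n}\|\Pi_{\eta_n}\bar\omega(t)\|_{L^2}\Big\}
&\ge\eta_n^{-14\gamma_n}-\eta_n^{-1/3}-2\eta_n^{-1}\\
&\ge\tfrac12\eta_n^{-14\gamma_n}.
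\end{align*}
As $\gamma_n\to0$ and $\eta_n\to\infty$, this gives (4). For any $\Phi$, the $x$-average of $W_\Phi$ is $\bar\omega$. Therefore
\[
\|W_\Phi(t)\|_{H^s}\ge\|\Pi_{\eta_n}\bar\omega(t)\|_{H^s}\ge c_s\,\eta_n^{s-14\gamma_n}\qquad\text{for all }t\ge2\eta_n .
\]
This proves the first limit in (3), and the second follows by taking $t=2\eta_n$. Letting $t\to\infty$ with $n$ fixed gives $\|\Pi_{\eta_n}u_\infty'\|_{H^s}\gtrsim\eta_n^{s-14\gamma_n}$, so $u_\infty\notin H^{1+s}$.
\end{proof}

\end{document}
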